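# A fully polynomial-size LP relaxation scheme for knapsack

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every knapsack polytope, of packing or covering type, has a linear programming relaxation of size polynomial in $n$ and $1/\varepsilon$ with integrality gap at most $1+\varepsilon$. The relaxation is independent of the objective function and can be constructed in deterministic polynomial time. This answers a question of Van Vyve and Wolsey. For min-knapsack, no polynomial-size relaxation with constant gap was previously known. The main tool compresses Sherali–Adams local distributions on arbitrarily large sets of variables to polynomial size, with inverse-polynomial error.

## 1. Introduction

Faenza, Verdugo, Verschae and Villagra [7] explain why the standard LP hierarchies perform poorly on symmetric polytopes. One of their applications is min-knapsack. There the integrality gap remains 2 after adding all knapsack-cover inequalities and applying $o(n)$ rounds of Sherali–Adams. They single out the search for better relaxations as an important open problem [7, Appendix B.2], and they ask for tightening techniques that symmetry does not harm. We solve this knapsack problem for all instances.

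An *extended formulation* of a polytope $Q\subseteq\mathbb R^n$ is a linear system, with auxiliary variables, whose feasible set projects onto $Q$. Throughout, a relaxation must be independent of the objective function. This is what allows it to be used inside a larger integer program.

### Previous results

**Packing.** Knapsack has had a fully polynomial-time approximation scheme since 1975 [11]. Van Vyve and Wolsey [19] asked for the polyhedral analogue: a formulation of size $\mathrm{poly}(n,1/\varepsilon)$ with gap $1+\varepsilon$ (see also [2, 6]). To my knowledge, the best known size is Bienstock's $n^{O(1/\varepsilon)}$ [2]. Even the existence of formulations of size $f(1/\varepsilon)\,n^{O(1)}$ is called a "notorious open problem" in [1].

**Covering.** The exponentially many knapsack-cover inequalities of Carr, Fleischer, Leung and Phillips [4] give gap 2. Bazzi, Fiorini, Huang and Svensson [1] obtained gap $2+\varepsilon$ with size $(1/\varepsilon)^{O(1)}n^{O(\log n)}$; see also [8]. Whether polynomial size allows any constant gap was left open in [15, 1, 5]. Bienstock and McClosky [3] obtained gap $1+\varepsilon$, but their LP depends on the objective.

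**Limits.** Exact formulations can require size $2^{\Omega(\sqrt n)}$ [14]. Polynomial-size approximation schemes without auxiliary variables do not exist [6].

### New results

**Theorem 1.** Let $w\in\mathbb Q^n_{\ge0}$, $D\in\mathbb Q_{\ge0}$ and $\varepsilon\in(0,1)$.

1. Let $P=\operatorname{conv}\{x\in\{0,1\}^n: w\cdot x\le D\}$. There is a polytope $Q$ with $P\subseteq Q\subseteq[0,1]^n$ and
$$\max_{x\in Q}c\cdot x\le(1+\varepsilon)\max_{x\in P}c\cdot x\qquad\text{for all }c\in\mathbb R^n.$$
2. Let $P=\operatorname{conv}\{x\in\{0,1\}^n: w\cdot x\ge D\}$ be nonempty. There is a polytope $Q$ with $P\subseteq Q\subseteq[0,1]^n$ and
$$\min_{x\in Q}c\cdot x\ge(1-\varepsilon)\min_{x\in P}c\cdot x\qquad\text{for all }c\in\mathbb R^n_{\ge0}.$$

In both cases $Q$ has an extended formulation with $\mathrm{poly}(n,1/\varepsilon)$ variables and constraints. It can be computed deterministically from $(w,D,\varepsilon)$ in time polynomial in the input length and $1/\varepsilon$.

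Part 2 can be applied to each row of a covering integer program. The result is a compact LP that satisfies all knapsack-cover inequalities up to a factor $1-\varepsilon$.

We prove a more general statement that allows side constraints. A *branching program of width $\omega$* has $\omega$ states, a start state $q_0$, a set of accepting states, and transition maps $\tau_1,\dots,\tau_n$. On input $x\in\{0,1\}^n$ it computes $q_j=\tau_j(q_{j-1},x_j)$ and accepts if $q_n$ is accepting.

**Theorem 2.** Let $X\ne\emptyset$ be the set of $x\in\{0,1\}^n$ that satisfy a given rational inequality $w\cdot x\le D$ and are accepted by a given branching program of width $\omega$. For every $\varepsilon\in(0,1)$ there is a polytope $Q$ with $X\subseteq Q\subseteq[0,1]^n$ and
$$\max_{x\in Q}c\cdot x\le\max_{x\in X}c\cdot x+\varepsilon\|c\|_\infty\qquad\text{for all }c\in\mathbb R^n.$$
It has an extended formulation of size $\mathrm{poly}(n,\omega,1/\varepsilon)$, computable in time polynomial in the input length and $1/\varepsilon$.

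Equivalently, every point of $Q$ lies within $\ell_1$-distance $\varepsilon$ of $\operatorname{conv}X$. The theorem covers cardinality-constrained knapsack and multiple-choice knapsack. It also covers budgeted $s$–$t$ paths in acyclic digraphs: read the arcs in topological order of their tails and remember the current vertex.

The degree of the polynomial is a very large absolute constant, and no practical efficiency is claimed.

### Method

For a fixed objective, the rounded dynamic program of [11] needs to know only which of polynomially many intervals contains the current partial weight. These intervals depend on the objective, and there are exponentially many possible intervals. An LP therefore cannot have a probability variable for each.

Our LP instead has variables for the distributions of short linear hashes of the leading bits of the partial weights. The probability of any dyadic interval can be read off from these variables. The difficulty is that a feasible LP point need not come from a true distribution. So the statement "hash collisions are rare" must itself follow from polynomially many linear inequalities. Section 3 constructs a hash family with this property. Section 4 uses it to compress the Sherali–Adams relaxation [17], and Section 5 runs the dynamic program on the compressed relaxation.

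Several ideas are borrowed. Encoding the layers of a computation to control error growth under local consistency comes from the no-signaling proofs of Kalai, Raz and Rothblum [12], where the locality is polylogarithmic. Tree hashing is due to Wegman and Carter [20]. Our reuse of seeds follows Nisan and Wigderson [13] and Trevisan [18], with the weak designs of Raz, Reingold and Vadhan [16]. Apart from textbook facts, the only result used without proof is the Frank–Tardos weight reduction [9].

Logarithms are to base 2.

## 2. Local certificates

We consider real-valued functions on $\mathbb F_2^N$. Inside an inequality, a bit is read as the real number 0 or 1.

A *window* is a finite set $W$ of $\mathbb F_2$-linear forms. A function is *$W$-local* if it is determined by the values of the forms in $W$. A *system* is a nonempty finite family $\mathcal W$ of windows, and its *size* is $\sum_{W\in\mathcal W}2^{|W|}$. We write
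$$f\preceq g\quad\text{over }\mathcal W$$
if $g-f$ is a sum of nonnegative functions, each local to some window of $\mathcal W$.

The following rules are immediate.

- If $g-f$ is nonnegative and $W$-local, then $f\preceq g$ over $\{W\}$.
- Inequalities can be added, averaged, chained and multiplied by nonnegative constants, over the union of their systems.
- If $f\preceq g$ over $\mathcal W$ and $0\preceq h$ over $\mathcal W'$, then $fh\preceq gh$ over the *join* $\mathcal W\vee\mathcal W'=\{W\cup W':W\in\mathcal W,\ W'\in\mathcal W'\}$. Its size is at most the product of the two sizes.
- An affine substitution $z=A\xi+b$ preserves $\preceq$ if each form $\alpha$ is replaced by $\alpha\circ A$. The size does not increase, and **the new system does not depend on $b$**.

The next lemma shows that bounding a product requires only one expensive certificate at a time.

**Lemma 3.** Suppose that, for $i=1,\dots,u$, we have $0\preceq f_i$ over a system of size at most $A$, and $f_i\preceq\gamma$ over a system of size at most $A'$. Then $f_1\cdots f_u\preceq\gamma^u$ over a system of size at most $uA^uA'$.

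*Proof.* Apply the rules to the identity
$$\gamma^u-\prod_i f_i=\sum_{i=1}^u\gamma^{u-i}(\gamma-f_i)\prod_{j<i}f_j.\qquad\square$$

We also need a certificate for the statement that either few of certain events occur, or some $u$ of them occur together.

**Lemma 4.** Let $t=2^a$, $1\le u\le t$ and $d=2a+2\le k$. For $p\in[t]$, let $v_p,v'_p\in\mathbb F_2^k$ be linear functions of $z$, and put $F_p=\mathbf 1[v_p\ne0,\ v'_p=0]$. Write $F_U=\prod_{p\in U}F_p$. Then
$$\sum_{p}F_p\ \preceq\ u+t\sum_{|U|=u}F_U$$
over a system of size at most $2^k\,t^u\,2^{2td+2uk}$.

*Proof.* Identify $\mathbb F_2^k$ with the field of order $2^k$. For $\theta$ in this field, let $\pi_\theta(v)$ be the first $d$ bits of $\theta v$. If $v\neq0$ and $\theta$ is uniform, then $\pi_\theta(v)=0$ with probability $2^{-d}$.

For each $\theta$ and each $u$-subset $U\subseteq[t]$, define a window $W_{\theta,U}$. It consists of the bits of $\pi_\theta(v_p),\pi_\theta(v'_p)$ for all $p$, together with the bits of $v_p,v'_p$ for $p\in U$. These windows form a system within the stated size bound.

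Fix $\theta$ and put
$$\tilde F_p=\mathbf 1[\pi_\theta(v_p)\ne0,\ \pi_\theta(v'_p)=0],\qquad \mathrm{Err}_p=\mathbf 1[\tilde F_p\ne F_p].$$
We claim that
$$\sum_p\tilde F_p\ \preceq\ u-1+t\sum_UF_U+t\sum_p\mathrm{Err}_p. \tag{1}$$
Partition $\mathbb F_2^N$ into cells according to the values of all $\pi_\theta(v_p)$ and $\pi_\theta(v'_p)$. It suffices to certify (1) multiplied by the indicator of each cell. On a cell every $\tilde F_p$ is constant. Each $F_U$ and each $\mathrm{Err}_p$, multiplied by the cell's indicator, is nonnegative and local to one of our windows.

If fewer than $u$ of the $\tilde F_p$ equal 1 on the cell, the certificate is immediate. Otherwise choose a set $U_0$ of $u$ such indices. On this cell,
$$F_{U_0}+\sum_{p\in U_0}\mathrm{Err}_p\ge1,$$
and this inequality is $W_{\theta,U_0}$-local. Since $\sum_p\tilde F_p\le t$, claim (1) follows.

Also $F_p\preceq\tilde F_p+\mathrm{Err}_p$. Add these inequalities to (1) and average over $\theta$:
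$$\sum_pF_p\preceq u-1+t\sum_UF_U+(t+1)\sum_p\mathbb E_\theta\,\mathrm{Err}_p.$$
The function $\mathbb E_\theta\,\mathrm{Err}_p$ depends only on $(v_p,v'_p)$ and is at most $2^{1-d}=1/(2t^2)$. Hence the last term is $\preceq1$. $\square$

## 3. A zero test with a certified error bound

Fix an integer $\ell$. Our budget for all sizes is $2^{O(\ell)}$.

**Definition.** Let $K,\lambda$ be positive integers and $k=K\lambda$. A *$K$-test of order $\lambda$* consists of linear maps
$$H_r:\mathbb F_2^{2^\lambda}\to\mathbb F_2^k\qquad(r\in\{0,1\}^k)$$
and a system of size at most $2^{K\ell}$ over which $e(z):=\Pr_r[H_rz=0]$ satisfies
$$z_s\,e(z)\preceq2^{-\lambda}\qquad\text{for every coordinate }s. \tag{2}$$

Shorter inputs are padded with zeros. Note that $e(0)=1$. Also $0\preceq e\preceq1$ over a system of size at most $4^k$, whose windows are the sets of rows of the maps $H_r$.

**Theorem 5.** There is an absolute constant $K$ such that, whenever $\ell$ is a sufficiently large power of 8, a $K$-test of order $\ell$ exists. Its maps and its system can be listed in time $2^{O(\ell)}$.

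Ordinary fingerprinting gives (2) as a pointwise inequality. The content of the theorem is the size of the certificate. We start from a test of order about $\log\ell$, where one window can contain the whole input, and apply the following lemma four times.

**Lemma 6.** For each $K$ there are $K'$ and $\lambda^*$ with the following property. Let $\lambda\ge\lambda^*$ be even, and let $m$ be a power of two with
$$(\log m)^3\le\lambda,\qquad m^3\le\ell,\qquad m\lambda\le\ell.$$
Then a $K$-test of order $\lambda$ yields, in time $2^{O(\ell)}$, a $K'$-test of order $m\lambda$. The implied constant depends only on $K$.

The idea is to hash along a tree of height $2m$. One tree has too large an error, and independent repetition uses too many random bits. We therefore run many correlated trees, all reading their seeds from one short random table. If they all fail, then many fail at the same height within a group whose lower levels use few table entries. Conditioned on those entries, these failures are independent.

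*Proof.* Call a system *small* if its size is $2^{O(\ell)}$, with the constant depending only on $K$. A union of $2^{O(\ell)}$ small systems is small, and so is a join of boundedly many. Every inequality below holds over a small system.

**Parameters.** Let $(H_r)$ be the given test, with its function $e$. Put
$$k=K\lambda,\quad\delta=2^{-\lambda},\quad B=2^{\lambda/2},\quad h=2m,\quad u=4m,\quad t=16m^2=2^a.$$
Since $a\le4+2\lambda^{1/3}$, we can choose $\lambda^*$ so that
$$2^{a^2}\le B,\qquad tk\le B,\qquad ht\le2^k,\qquad 2a+2\le k.$$
In particular $Bk\le2^\lambda$, so $H_r$ can be applied to $B$ blocks of $k$ bits each. We also have $uk=O(\ell)$, $ua=O(\ell)$ and $ta=O(m^3)=O(\ell)$. Thus the system in Lemma 4 is small.

Call a function *basic* if it has the form $\mathbf 1[v\ne0]\,e(c)$, where $c$ is a linear function of $z$ with at most $2^\lambda$ bits and $v$ is a block of $k$ coordinates of $c$. A basic function is $\succeq0$ over a system of size at most $8^k$. By (2), it also satisfies
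$$\mathbf 1[v\ne0]\,e(c)\preceq\sum_{j=1}^kv_j\,e(c)\preceq k\delta.$$
Lemma 3 now gives, over a small system,
$$f_1\cdots f_u\preceq(k\delta)^u\qquad\text{for any basic }f_1,\dots,f_u. \tag{3}$$

**A design.** Choose sets $\Gamma_1,\dots,\Gamma_h\subseteq[a]\times[a]$, each the graph of a function $[a]\to[a]$, such that
$$\sum_{j<i}2^{|\Gamma_i\cap\Gamma_j|}\le3h\qquad\text{for all }i. \tag{4}$$
They can be chosen one at a time. Indeed, if $\Gamma_i$ is the graph of a uniformly random function, each summand has expectation $(1+1/a)^a<3$.

Let $Y=\{0,1\}^{[a]\times[a]}$, so $|Y|\le B$. For $y\in Y$, regard the restriction $y|_{\Gamma_i}$ as an element of $\{0,1\}^a$.

**The new test.** Let $\rho:[h]\times\{0,1\}^a\to\{0,1\}^k$ be a random table in which any $3h+u$ entries are independent and uniform. To obtain it, evaluate a uniformly random polynomial of degree less than $3h+u$ over $\mathbb F_{2^k}$ at $ht$ distinct points. This uses $10mk$ random bits.

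The input $z$ has $2^{m\lambda}=B^h$ bits, which we place at the leaves of a complete $B$-ary tree of height $h$. For each $\rho$ and $y\in Y$, label the nodes by vectors in $\mathbb F_2^k$ as follows.

- Leaf $s$ gets the label $(z_s,0,\dots,0)$.
- A node at height $i\ge1$ gets the image of its children's concatenated labels under $H_r$, where $r=\rho(i,y|_{\Gamma_i})$.

Let $G_\rho z$ be the concatenation of the root labels over all $y\in Y$. It is linear in $z$ and has at most $Bk$ bits. The new test draws $\rho$ and independent seeds $r_1,\dots,r_u$, and outputs
$$(H_{r_1}G_\rho z,\ \dots,\ H_{r_u}G_\rho z).$$
It uses $14mk$ seed bits and $4mk$ output bits. The probability that the output is zero is
$$e'(z)=\mathbb E_\rho\,g_\rho(z),\qquad\text{where } g_\rho(z)=e(G_\rho z)^u.$$
The function $g_\rho$ is an average of indicators, each local to $uk$ forms. Hence $0\preceq g_\rho\preceq1$.

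**Step 1: locating failures.** Fix a leaf $s$. Let $v^i(\rho,y)$ be the label of its ancestor at height $i$, and put
$$F_i(\rho,y)=\mathbf 1[v^{i-1}(\rho,y)\ne0,\ v^i(\rho,y)=0].$$
Summing the local inequalities $\mathbf 1[v^{i-1}\ne0]\preceq F_i+\mathbf 1[v^i\ne0]$ gives
$$z_s\preceq\sum_{i=1}^hF_i(\rho,y)+\mathbf 1[v^h(\rho,y)\ne0]. \tag{5}$$

For a given $i$, write $y=(y',p)$, where $p=y|_{\Gamma_i}$ and $y'$ consists of the remaining bits. For a $u$-subset $U\subseteq\{0,1\}^a$, put
$$F_{i,y',U}(\rho)=\prod_{p\in U}F_i(\rho,(y',p)).$$
For fixed $\rho,i,y'$, Lemma 4 gives
$$\mathbb E_pF_i(\rho,(y',p))\preceq \frac ut+\sum_UF_{i,y',U}(\rho).$$
Now average (5) over $y$. Since $hu/t=1/2$, we obtain
$$z_s\preceq\tfrac12+\Phi_\rho+\Psi_\rho, \tag{6}$$
where
$$\Phi_\rho=\sum_{i=1}^h\mathbb E_{y'}\sum_UF_{i,y',U}(\rho),\qquad\Psi_\rho=\mathbb E_y\mathbf 1[v^h(\rho,y)\ne0].$$
Both $\Phi_\rho$ and $\Psi_\rho$ are $\succeq0$.

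**Step 2: bounding $\Phi_\rho$.** Fix $i,y',U$. As $p$ varies, the labelings indexed by $(y',p)$ use exactly $2^{|\Gamma_i\cap\Gamma_j|}$ table entries at height $j$. By (4), they use at most $3h$ entries at heights below $i$. Condition on the values of these entries.

For each $p$, let $c_p$ be the concatenated labels of the children of the height-$i$ ancestor of $s$. After conditioning, $c_p$ is a fixed linear function of $z$, and $v^{i-1}(\rho,(y',p))$ is one of its blocks. The $u$ seeds $\rho(i,p)$, $p\in U$, are still independent and uniform. So the conditional expectation of $F_{i,y',U}(\rho)$ is exactly the function
$$\prod_{p\in U}\mathbf 1[v^{i-1}(\rho,(y',p))\ne0]\;e(c_p).$$
This is a product of $u$ basic functions. Apply (3), average over the conditioned values and $y'$, and sum over $i$ and $U$:
$$\mathbb E_\rho\Phi_\rho\preceq h\,t^u(k\delta)^u. \tag{7}$$

**Step 3: bounding $g_\rho\Psi_\rho$.** The root label $v^h(\rho,y)$ is a block of $G_\rho z$. Hence $g_\rho\,\mathbf 1[v^h(\rho,y)\ne0]$ is the $u$-th power of a basic function. By (3),
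$$g_\rho\Psi_\rho\preceq(k\delta)^u. \tag{8}$$

**Step 4: conclusion.** Multiply (6) by $z_sg_\rho$. Using $z_s^2=z_s$, $0\preceq z_s\preceq1$ and $0\preceq g_\rho\preceq1$, we get
$$\tfrac12z_sg_\rho\preceq z_sg_\rho(\Phi_\rho+\Psi_\rho)\preceq\Phi_\rho+g_\rho\Psi_\rho.$$
Average over $\rho$ and apply (7) and (8). Since $tk\delta\le1/B$,
$$z_se'(z)\preceq2(h+1)(tk\delta)^u\le(4m+2)\,2^{-2m\lambda}\le2^{-m\lambda}.$$

There are $2^{O(\ell)}$ choices of $s,\rho,y,i,U$ and of the conditioned values, so the total system is small. Choose $K'\ge14K$ such that its size is at most $2^{K'\ell}$. Pad the seed with unused bits, and the output with zeros, to length $K'm\lambda$.

The field and the design can be found by exhaustive search in time $2^{O(\ell)}$. All maps and windows were described explicitly and can be listed in the same time. $\square$

*Proof of Theorem 5.* Let $\lambda_0$ be the largest power of two that is at most $\log\ell$. For $r$ in the field of order $2^{2\lambda_0}$, put
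$$H_rz=\sum_{j=1}^{2^{\lambda_0}}z_jr^{j-1}.$$
For $z\ne0$ this polynomial in $r$ has fewer than $2^{\lambda_0}$ roots. So $z_se(z)\le2^{-\lambda_0}$ pointwise. The single window of all $2^{\lambda_0}\le\ell$ coordinates certifies this, and we have a 2-test of order $\lambda_0$.

Apply Lemma 6 four times, with
$$m=\lambda_0^3,\qquad \ell^{1/3},\qquad\ell^{1/3},\qquad\ell^{1/3}/\lambda_0^4.$$
For large $\ell$ these are powers of two with $m^3\le\ell$. The resulting orders are $\lambda_0^4$, $\lambda_0^4\ell^{1/3}$, $\lambda_0^4\ell^{2/3}$ and $\ell$, all at most $\ell$.

The condition $(\log m)^3\le\lambda$ holds in the first application because $(3\log\lambda_0)^3\le\lambda_0$ for large $\ell$. It holds in the other three because $\log m\le\frac13\log\ell\le\lambda_0$ and $\lambda\ge\lambda_0^4$. Since there are only four applications, the final $K$ and all thresholds $\lambda^*$ are absolute constants. $\square$

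## 4. Compressing Sherali–Adams

Sherali–Adams describes a distribution on a set $S$ of variables using $2^{|S|}$ LP variables. The next theorem provides such distributions approximately, for polynomially many prescribed sets of any size.

Let $V$ be a set of Boolean variables. Let $\mathcal S$ be a family of subsets of $V$ containing $\emptyset$ and all singletons. A *check* is a Boolean circuit of fan-in at most two whose set of input variables belongs to $\mathcal S$.

**Theorem 7.** Suppose we are given $V$, $\mathcal S$, a list of checks and $\eta\in(0,1)$. Let $N$ be $|V|+|\mathcal S|$ plus the total number of gates. In time $\mathrm{poly}(N,1/\eta)$ one can construct an extended formulation of a polytope $R\subseteq[0,1]^V$ that contains every $0/1$ assignment accepted by all checks, and has the following property.

For every $x\in R$ there are numbers $p(S,b)\ge0$, for $S\in\mathcal S$ and $b\in\{0,1\}^S$, such that:

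- **(a)** $p(\emptyset)=1$, and $|p(\{s\},1)-x_s|\le\eta$ for all $s\in V$.
- **(b)** If $s\notin S$ and both $S$ and $S'=S\cup\{s\}$ lie in $\mathcal S$, then
$$|p(S,b)-p(S',b0)-p(S',b1)|\le\eta,$$
where $b0,b1$ are the two extensions of $b$ to $S'$.
- **(c)** If a check with input set $S$ rejects $b$, then $p(S,b)\le\eta$.

*Proof.* We may assume that the output of each check is a gate. Add a variable for every gate, obtaining a set $V^+$. For each check, with input set $S$ and gates $g_1,g_2,\dots$ in topological order, add all sets $S\cup\{g_1,\dots,g_i\}$ to $\mathcal S$. Call the resulting family $\mathcal S^+$. Then $|V^+|\le N$ and $|\mathcal S^+|\le N$.

Take the test of Theorem 5, and put $k=K\ell$, $\delta=2^{-\ell}$ and $\gamma=(kN+1)\delta$. Choose $\ell=O(\log(N/\eta))$ so that $2^\ell\ge N$ and $4N\gamma\le\eta$. For $z\in\mathbb F_2^{V^+}$ and $S\in\mathcal S^+$, let $e_S(z)=e(z|_S)$. In particular $e_\emptyset=1$.

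**Certified inequalities.** Over an explicit system of size $2^{O(\ell)}$, for all $S\in\mathcal S^+$,
$$0\preceq e_S\preceq1,\qquad z_se_S\preceq\delta\ \ (s\in S),\qquad1-e_S\preceq k\sum_{s\in S}z_s. \tag{9}$$
Only the last inequality needs proof. The indicator $\mathbf 1[H_r(z|_S)\ne0]$ is $\preceq$ the sum of the $k$ output bits. Each output bit is a parity of some coordinates in $S$. Add these coordinates one at a time, using $\alpha\oplus z_s\preceq\alpha+z_s$ over the window $\{\alpha,z_s\}$. This shows that each output bit is $\preceq\sum_{s\in S}z_s$. Now average over $r$.

Let $\mathcal W_0$ consist of this system and all sets of at most three coordinates. Put $\mathcal W=\mathcal W_0\vee\mathcal W_0\vee\mathcal W_0$, which has size $\mathrm{poly}(N,1/\eta)$. All remaining inequalities hold over $\mathcal W$.

Suppose $S$ and $S'=S\cup\{s\}$ lie in $\mathcal S^+$, with $s\notin S$. Put $f=e_S(1-z_s)$ and $g=e_{S'}$. By (9),
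$$0\preceq g(1-f)=g(1-e_S)+g\,e_Sz_s\preceq k\sum_{j\in S}gz_j+gz_s\preceq\gamma,$$
and, using $(1-z_s)z_s=0$,
$$0\preceq f(1-g)\preceq k\sum_{j\in S'}e_S(1-z_s)z_j\preceq k\sum_{j\in S}e_Sz_j\preceq\gamma.$$
Since $g-f=g(1-f)-f(1-g)$, it follows that
$$-\gamma\preceq e_{S'}-e_S(1-z_s)\preceq\gamma. \tag{10}$$

**The LP.** Let $\Lambda$ be the union of the linear spans of the windows in $\mathcal W$. Introduce a real variable $\mu_\alpha$ for each $\alpha\in\Lambda$. The characters $\chi_\alpha(\xi)=(-1)^{\alpha(\xi)}$ form a basis for the real functions of $\xi\in\mathbb F_2^{V^+}$. Define a linear functional $\tilde{\mathbb E}$ by $\tilde{\mathbb E}\chi_\alpha=\mu_\alpha$ for $\alpha\in\Lambda$, and $\tilde{\mathbb E}\chi_\alpha=0$ otherwise.

For a gate $g$, let $\nu_g(\xi)$ be the indicator that $\xi_g$ differs from the value that $g$ computes from its inputs in $\xi$. The constraints are:

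1. $\mu_0=1$.
2. $\tilde{\mathbb E}\prod_{\alpha\in W}\frac{1\pm\chi_\alpha}{2}\ge0$ for every $W\in\mathcal W$ and every choice of signs.
3. $\tilde{\mathbb E}\nu_g=0$ for every gate $g$, and $\tilde{\mathbb E}\xi_o=1$ for every output gate $o$.
4. $x_s=\tilde{\mathbb E}\xi_s$ for every $s\in V$.

This linear system in $(x,\mu)$ can be written down in time $\mathrm{poly}(N,1/\eta)$. Let $R$ be its projection to $x$. Constraint 2, applied to single coordinates, gives $R\subseteq[0,1]^V$.

Given an assignment accepted by all checks, extend it to $\xi^*$ by evaluating the gates, and set $\mu_\alpha=\chi_\alpha(\xi^*)$. Then $\tilde{\mathbb E}f=f(\xi^*)$ for every $f$ local to a window. So all constraints hold, and the assignment lies in $R$.

**The numbers $p(S,b)$.** Fix any feasible $(x,\mu)$. Every nonnegative $W$-local function is a nonnegative combination of the products in constraint 2. Therefore $f\preceq g$ over $\mathcal W$ implies $\tilde{\mathbb E}f\le\tilde{\mathbb E}g$.

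The substitution $z=\xi+b$ does not change the windows. So we may apply $\tilde{\mathbb E}$ to (9) and (10) with $z=\xi+b$, for every $b\in\mathbb F_2^{V^+}$. Define
$$p(S,b)=\tilde{\mathbb E}\,e_S(\xi+b)\ge0,$$
which depends only on $b|_S$.

For (a), use (10) with $S=\emptyset$ and $b_s=1$, so that $1-z_s=\xi_s$. For (b), add the two instances of (10) with $b_s=0$ and $b_s=1$. The two functions $1-z_s$ sum to 1, so the error is at most $2\gamma\le\eta$.

For (c), extend $b$ to the gates of the check by evaluating it. Put $S_i=S\cup\{g_1,\dots,g_i\}$. If $\xi$ and $b$ agree on the inputs of $g_i$, and $\xi$ respects this gate, then they agree on $g_i$. Hence, over a window of at most three coordinates,
$$z_{g_i}\preceq\nu_{g_i}+\sum_{j\text{ input of }g_i}z_j.$$
Multiplying by $e_{S_{i-1}}$ and using (9) gives $e_{S_{i-1}}z_{g_i}\preceq\nu_{g_i}+2\delta$. Together with (10) and constraint 3, this yields
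$$p(S_{i-1},b)\le p(S_i,b)+\gamma+2\delta.$$
The last set $S_*$ contains the output gate $o$. As $b_o=0$, we have $z_o=\xi_o$, and so
$$e_{S_*}\preceq e_{S_*}z_o+(1-z_o)\preceq\delta+1-\xi_o.$$
Thus $p(S_*,b)\le\delta$, and $p(S,b)\le N(\gamma+2\delta)+\delta\le4N\gamma\le\eta$. $\square$

## 5. Proofs of the main theorems

### Proof of Theorem 2

**Preprocessing.** Frank and Tardos [9] give a polynomial-time algorithm with the following guarantee. Given $v\in\mathbb Q^d$ and a positive integer $r$, it finds $\bar v\in\mathbb Z^d$ with $\|\bar v\|_\infty\le2^{4d^3}r^{d(d+2)}$ such that $\operatorname{sign}(\bar v\cdot y)=\operatorname{sign}(v\cdot y)$ for all integer vectors $y$ with $\|y\|_1\le r-1$.

Apply this to $v=(w,D)$ with $r=n+2$. The set $X$ is unchanged, and $w,D$ become integers with $O(n^3)$ bits. By replacing $x_j$ with $1-x_j$ where necessary, we may also assume $w\ge0$.

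Choose the least $L_0\ge1$ with $\sum_jw_j<2^{L_0}$. Add unreachable states so that the states are $0,\dots,2^{L_1}-1$, with $2^{L_1}\le2\omega$. Put $L=L_0+L_1$.

A *configuration* is a pair $\sigma=(q,a)$, where $q$ is a state and $0\le a<2^{L_0}$ is an integer. We identify it with the $L$-bit integer $q2^{L_0}+a$. It is *accepting* if $q$ is accepting and $a\le D$. For configurations $\sigma=(q,a)$ and $\sigma'$, and a bit $\beta$, write
$$\sigma\xrightarrow{j,\beta}\sigma'\qquad\text{if }\sigma'=(\tau_j(q,\beta),\ a+\beta w_j).$$
Every $x\in X$ has a run $\sigma_0=(q_0,0),\sigma_1,\dots,\sigma_n$ that ends in an accepting configuration.

A *dyadic interval* is the set of configurations with a prescribed prefix of leading bits. The prefix may be empty.

**The relaxation.** Put
$$C=\lceil(n+1)/\varepsilon\rceil,\qquad M=2nC,\qquad T=1+2\omega L(2M+1),\qquad\eta=\frac1{14nMT^2}.$$
Let $V$ consist of $x_1,\dots,x_n$ and the bits of $\sigma_0,\dots,\sigma_n$. Let $\mathcal S$ contain the singletons and, for each $j\in[n]$, every set formed by a prefix of $\sigma_{j-1}$, a prefix of $\sigma_j$, and possibly $x_j$. An assignment to a prefix is the same thing as a dyadic interval. We use two kinds of checks.

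- For each $j$ and each pair of prefix lengths, a check reads the two prefixes and $x_j$. It accepts $(J,\beta,J')$ if and only if $\sigma\xrightarrow{j,\beta}\sigma'$ for some $\sigma\in J$ and $\sigma'\in J'$.
- For each prefix length, a check reads that prefix of $\sigma_n$. It accepts $J$ if and only if $J$ contains an accepting configuration.

These checks have explicit circuits of size $\mathrm{poly}(n,\omega)$, since for each state $q$ one only has to test whether two integer intervals intersect.

Apply Theorem 7, and let $Q$ be the projection of $R$ onto $(x_1,\dots,x_n)$. The run of any $x\in X$ passes all checks, so $X\subseteq Q$. The size is $\mathrm{poly}(n,\omega,1/\varepsilon)$. No objective function has been used so far.

**The value functions.** Now fix $c\in\mathbb Z^n$ with $\|c\|_\infty\le C$, and let $\mathrm{OPT}=\max_{y\in X}c\cdot y$. We show that
$$c\cdot x\le\mathrm{OPT}+1\qquad\text{for all }x\in Q. \tag{11}$$

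For $0\le j\le n$, define
$$\varphi_j(q,a)=\max\Big\{\sum_{i\le j}c_iy_i\ :\ y\in\{0,1\}^j\text{ leads from }q_0\text{ to }q,\ \ \sum_{i\le j}w_iy_i\le a\Big\}.$$
If there is no such $y$, set $\varphi_j(q,a)=(j-2n)C$. This default is at most $-jC$, so it does not exceed any attained value. Thus $\varphi_j$ is integer-valued and nondecreasing in $a$, and $|\varphi_j|\le M$.

We have $\varphi_0\le0$, and $\varphi_n(\sigma)\le\mathrm{OPT}$ for every accepting $\sigma$. Moreover,
$$\varphi_j(\sigma')\ge\varphi_{j-1}(\sigma)+\beta c_j\qquad\text{whenever }\sigma\xrightarrow{j,\beta}\sigma'. \tag{12}$$
To see (12), append $\beta$ to a vector attaining $\varphi_{j-1}(\sigma)$. If there is no such vector, the right side is at most $(j-2n)C\le\varphi_j(\sigma')$.

As a function of the integer $\sigma$, each $\varphi_j$ changes value at most $2\omega(2M+1)$ times. Start with the interval of all configurations, and repeatedly bisect any interval on which $\varphi_j$ is not constant. At each of the $L$ levels, at most $2\omega(2M+1)$ intervals are bisected. This produces a partition $\mathcal J_j$ into at most $T$ dyadic intervals, on each of which $\varphi_j$ has a constant value $\varphi_j(J)$.

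**An approximate flow.** Fix $x\in Q$, lift it to $R$, and take the numbers given by Theorem 7. Write $p_j(J)$ for the number attached to "$\sigma_j\in J$". Write $p_j(J,\beta,J')$ for the number attached to "$\sigma_{j-1}\in J$, $x_j=\beta$, $\sigma_j\in J'$".

By (b), bisecting an interval or splitting on $x_j$ changes a sum of these numbers by at most $\eta$. Follow the bisections that produced the partitions, and use (a). With $J$ ranging over $\mathcal J_{j-1}$ and $J'$ over $\mathcal J_j$, we obtain
$$\begin{aligned}
\Big|\sum_{\beta,J'}p_j(J,\beta,J')-p_{j-1}(J)\Big|&\le2T\eta,\\
\Big|\sum_{J,\beta}p_j(J,\beta,J')-p_j(J')\Big|&\le2T\eta,\\
\Big|\sum_{J,J'}p_j(J,1,J')-x_j\Big|&\le T^2\eta.
\end{aligned}\tag{13}$$
In the same way, $\big|\sum_{J\in\mathcal J_n}p_n(J)-1\big|\le T\eta$.

Put $\Pi_j=\sum_{J\in\mathcal J_j}p_j(J)\varphi_j(J)$ and
$$\Delta_j=\sum_{J,\beta,J'}p_j(J,\beta,J')\,\big(\varphi_j(J')-\varphi_{j-1}(J)-\beta c_j\big).$$
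If the check accepts $(J,\beta,J')$, the corresponding term is nonnegative by (12). If it rejects, the term is at least $-3M\eta$ by (c). There are at most $2T^2$ terms, so
$$\Delta_j\ge-6MT^2\eta.$$
On the other hand, (13) gives
$$\Delta_j\le\Pi_j-\Pi_{j-1}-c_jx_j+5MT^2\eta.$$
Combining the two bounds and summing over $j$,
$$c\cdot x\le\Pi_n-\Pi_0+11nMT^2\eta.$$

We have $\Pi_0\le0$. An interval $J\in\mathcal J_n$ with $\varphi_n(J)>\mathrm{OPT}$ contains no accepting configuration, so $p_n(J)\le\eta$ by (c). Since $|\mathrm{OPT}|\le M$,
$$\Pi_n=\mathrm{OPT}\sum_Jp_n(J)+\sum_Jp_n(J)\big(\varphi_n(J)-\mathrm{OPT}\big)\le\mathrm{OPT}+3MT\eta.$$
Therefore $c\cdot x\le\mathrm{OPT}+14nMT^2\eta=\mathrm{OPT}+1$, which proves (11).

**Real objectives.** Let $c\in\mathbb R^n$ with $\|c\|_\infty=1$, and round $Cc$ to a nearest integer vector $c'$. Then $\|c'\|_\infty\le C$, and $|c'\cdot y-Cc\cdot y|\le n/2$ for all $y\in[0,1]^n$. Applying (11) to $c'$ gives
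$$\max_{x\in Q}c\cdot x\le\max_{x\in X}c\cdot x+\frac{n+1}{C}\le\max_{x\in X}c\cdot x+\varepsilon.$$
Scaling $c$ completes the proof. $\square$

### Proof of Theorem 1

We use Theorem 2 with the one-state program that accepts every input.

*Packing.* Fix $x_j=0$ for all items with $w_j>D$, and apply Theorem 2 to the remaining items. Let $c^+$ be the positive part of $c$ on these items. The objectives $c$ and $c^+$ have the same maximum $\mathrm{OPT}$ over $P$. Each remaining item is feasible on its own, so $\|c^+\|_\infty\le\mathrm{OPT}$. For $x\in Q$,
$$c\cdot x\le c^+\cdot x\le(1+\varepsilon)\mathrm{OPT}.$$

*Covering.* Apply Theorem 2 to the inequality $-w\cdot x\le-D$. Let $c\ge0$ have minimum $\mathrm{OPT}$ over $P$, and put $c'_j=\min(c_j,\mathrm{OPT})$. A feasible set containing a truncated item has $c'$-cost at least $\mathrm{OPT}$, and every other feasible set keeps its cost. So $c'$ also has minimum $\mathrm{OPT}$. For $x\in Q$, Theorem 2 with objective $-c'$ gives
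$$c\cdot x\ge c'\cdot x\ge\mathrm{OPT}-\varepsilon\|c'\|_\infty\ge(1-\varepsilon)\mathrm{OPT}.\qquad\square$$

## 6. A consequence for general 0/1 sets

Theorem 7 is not specific to knapsack. If $X\subseteq\{0,1\}^n$ is defined by a small Boolean *formula*, then a small relaxation of $X$ satisfies $\|x-y\|_1\ge1$ for every $0/1$ point $y\notin X$ [8]. For *circuits*, Hrubeš [10] obtains a linear-size LP with some positive margin in place of 1. At polynomial size, the margin can be made nearly optimal.

**Corollary 8.** Suppose $X\subseteq\{0,1\}^n$ is decided by a circuit of size $s$, and let $\varepsilon\in(0,1)$. There is a polytope $Q\supseteq X$ with an extended formulation of size $\mathrm{poly}(n,s,1/\varepsilon)$ such that $\|x-y\|_1\ge1-\varepsilon$ for all $x\in Q$ and all $y\in\{0,1\}^n\setminus X$.

*Proof.* Apply Theorem 7 with the circuit as the only check and $\eta=\varepsilon/(n+1)^2$. Let $\mathcal S$ consist of $\emptyset$ and the sets $[i]\cup\{j\}$ for $0\le i<j\le n$. Take $Q=R$.

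Fix $x\in Q$ and $y\notin X$, and put $d_j=|x_j-y_j|$. By (a) and (b), $p(\{j\},1-y_j)\le d_j+2\eta$. By (b) and nonnegativity, specifying one more coordinate increases $p$ by at most $\eta$. Hence
$$p\big([j],(y_1,\dots,y_{j-1},1-y_j)\big)\le d_j+(j+1)\eta.$$
Using (b) again,
$$p([j],y|_{[j]})\ge p([j-1],y|_{[j-1]})-d_j-(n+2)\eta.$$
Sum over $j$ and apply (c) to get $\eta\ge p([n],y)\ge1-\|x-y\|_1-n(n+2)\eta$. This is the claim. $\square$
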